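\documentclass[11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{exmp}[prop]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\renewcommand{\labelenumi}{\alph{enumi}.}

\title{Monotone and Optimal Transport Plans of Infinite Mass}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study quadratic transport from Lebesgue measure on $\R^d$ to a measure $\eta$ of infinite mass, where $c$-monotonicity has to take the place of optimality. For every stationary ergodic random measure $\eta$ of intensity one we construct a $c$-monotone plan which has stationary increments and is asymptotic to the identity. We prove that $\eta$ determines this plan up to a translation. No assumption on higher moments, mixing or regularity is needed. If finite cost per unit volume can be achieved at all, a stationary plan is optimal if and only if it is $c$-monotone and has no drift. For deterministic $\eta$ which is equidistributed at a polynomial rate we find all $c$-monotone plans: up to translation there is exactly one for each positive definite matrix of determinant one. This extends the J\"orgens--Calabi--Pogorelov theorem to rough, non-periodic data, and it applies to almost every realization of a Poisson process.
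\end{abstract}

\section{Introduction}

Let $\lambda$ be Lebesgue measure on $\R^d$, let $\eta$ be a locally finite Borel measure on $\R^d$, and let $c(x,y)=|x-y|^2$. We write $\Pi(\lambda,\eta)$ for the set of measures on $\R^d\times\R^d$ with marginals $\lambda$ and $\eta$. A plan $\pi\in\Pi(\lambda,\eta)$ is \emph{$c$-monotone} if
\[
\sum_{i=1}^n c(x_i,y_i)\le \sum_{i=1}^n c(x_i,y_{i+1}),\qquad y_{n+1}:=y_1,
\]
for all points $(x_1,y_1),\dots,(x_n,y_n)$ of its support.

For probability measures and plans of finite cost this condition is equivalent to optimality. Beiglb\"ock, Goldstern, Maresch and Schachermayer \cite{BGMS} proved the equivalence for all finite nonnegative Borel costs. When the mass is infinite, total costs can in general no longer be compared, but $c$-monotonicity keeps its meaning. We ask whether $c$-monotone plans exist, how many there are, and whether they minimize the cost per unit volume when that is finite.

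We first fix some language. The Monge--Amp\`ere measure of a convex function $u$ is $Mu(E)=\lambda(\partial u(E))$, and $u^*$ is its Legendre transform. Suppose that $\eta$ charges every half-space, as it does in all our theorems. By Rockafellar's theorem the $c$-monotone plans are precisely the measures $(\mathrm{id},\nabla u^*)_\#\lambda$ with
\[
u:\R^d\to\R\ \text{ convex and superlinear},\qquad Mu=\eta .
\]
(The domains of $u$ and $u^*$ are convex and carry $\eta$ and $\lambda$, so both functions are finite.) We call $u$ the \emph{potential} of the plan. It is unique up to a constant. Adding $b\cdot y$ to $u$ replaces the plan by its \emph{translate}, the image under $(x,y)\mapsto(x+b,y)$. Thus a plan up to translation corresponds to the class $[u]$ of its potential modulo affine functions.

\begin{defn}
Let $\cA$ be the set of symmetric positive definite matrices of determinant one, and put $q_A(y)=\frac12\,y\cdot Ay$. A convex function $u$, or the corresponding plan, has \emph{type} $A\in\cA$ if $u(y)=q_A(y)+o(|y|^2)$ as $|y|\to\infty$.
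\end{defn}

Now let $\eta$ be random. The shifts are $\theta_h\eta=\eta(\cdot+h)$ and $\theta_h[u]=[u(\cdot+h)]$. Plans are allowed to use randomness beyond that of $\eta$.

\begin{defn}
A random $c$-monotone plan with potential $u$ has \emph{stationary increments} if the law of $(\eta,[u])$ is invariant under all shifts.
\end{defn}

For a point process this says that the shapes and relative positions of the cells $\partial u(y)$ are stationary. Nothing is required of the vector from a point $y$ to its cell.

\begin{theorem}\label{T1}
Let $\eta$ be a stationary ergodic random measure of intensity one on $\R^d$, and let $A\in\cA$.
\begin{enumerate}
\item There is a $c$-monotone plan of type $A$ with stationary increments.
\item There is a measurable map $U_A$ such that the potential of every such plan satisfies $[u]=U_A(\eta)$ almost surely.
\end{enumerate}
\end{theorem}

These plans are also the local limits of finite optimal transports at typical points, whatever the boundary condition (Corollary~\ref{limit}). Neither the type nor the translation can be omitted from the statement.

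\begin{exmp}\label{lattice}
Let $\eta$ be counting measure on $\Z^d$ and let $A\in\cA$. The largest convex function lying below $q_A$ on $\Z^d$ is a potential of type $A$. For $A=I$ the plan sends $x$ to the nearest lattice point. Its translates are $c$-monotone, but they have strictly larger cost per unit volume.
\end{exmp}

\subsection{Background of the problem}

For probability measures, with an absolutely continuous source, the $c$-monotone plan exists and is unique. This is due to Brenier \cite{Br} under moment assumptions and to McCann \cite{Mc95} without them. Theorem~\ref{T1} is a counterpart of McCann's theorem for stationary random measures. Villani \cite[Problem 2.25]{Vi} asked whether $c$-monotonicity implies optimality for arbitrary probability marginals. The question was answered in \cite{Pr,ST} and led to \cite{BGMS}.

\medskip
\emph{Stationary transport.} Huesmann and Sturm \cite{HS} and Huesmann \cite{Hu} constructed a unique optimal stationary plan under the assumption that the cost per unit volume can be finite. For the quadratic cost this excludes the planar Poisson process. In that case even stationary $c$-monotone plans fail to exist: Huesmann, Mattesini and Otto \cite{HMO} prove this for matchings and note that the proof applies to transport from $\lambda$. Goldman, Huesmann and Otto \cite{GHO} obtained a $c$-monotone plan for the planar Poisson process from a quantitative regularity theory, as a subsequential limit of recentered optimal plans on tori. It is stationary at the level of second differences, and we take this notion from them. Theorem~\ref{T1} gives existence for every ergodic $\eta$, and it adds uniqueness. Holroyd, Janson and W\"astlund \cite{HJW} classified all locally minimal matchings of Poisson points on the line, without assuming stationarity.

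\medskip
\emph{Entire solutions.} For $\eta=\lambda$, the theorem of J\"orgens, Calabi and Pogorelov \cite{Jo,Cal,Po} says that all potentials are quadratic. Caffarelli and Li treated compactly supported perturbations of $\lambda$ \cite{CL03} and positive H\"older continuous periodic densities \cite{CL04}. The periodic theorem was extended to densities bounded above and below in \cite{LL}, and to periodic measures in \cite{JLTT}. The periodic arguments use that lattice translates of a solution solve the same equation. This is not available for a Poisson sample.

\subsection{Optimality}

A random plan $\pi\in\Pi(\lambda,\eta)$ is \emph{stationary} if the law of $(\eta,\pi)$ is invariant under simultaneous shifts of $x$ and $y$. Its cost per unit volume and its \emph{drift} are
\[
I_c[\pi]=\E\int_{[0,1)^d\times\R^d}c\,d\pi,\qquad
b(\pi)=\lim_{R\to\infty}\frac1{\lambda(B_R)}\int_{B_R\times\R^d}(x-y)\,d\pi ,
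\]
where $B_R$ is the open ball of radius $R$ about the origin. We call $\pi$ \emph{optimal} if it minimizes $I_c$ among stationary plans. Example~\ref{lattice}, with a uniformly shifted lattice, shows that the equivalence proved in \cite{BGMS} does not carry over literally. The drift is the only obstruction.

\begin{theorem}\label{T2}
Let $\eta$ be a stationary ergodic random measure of intensity one which admits a stationary plan with $I_c<\infty$. For a stationary plan $\pi$ the following are equivalent:
\begin{enumerate}
\item $\pi$ is optimal.
\item Almost surely, $\pi$ is $c$-monotone and $b(\pi)=0$.
\end{enumerate}
Every stationary $c$-monotone plan $\pi$ is a translate of the unique optimal plan, and it satisfies $I_c[\pi]=\min I_c+\E|b(\pi)|^2$.
\end{theorem}

No integrability is assumed for $\pi$ itself.

\subsection{All monotone plans}

Under a quantitative hypothesis on $\eta$ we can dispense with stationarity and with any growth condition on the potential.

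\begin{defn}\label{equi}
The measure $\eta$ is \emph{equidistributed} if there are $C,\delta>0$ such that
\[
|\eta(Q)-\lambda(Q)|\le C\,r^{-\delta}\lambda(K)
\]
whenever $r\ge1$, $Q$ is a half-open parallelepiped, and $K$ is a bounded convex set containing $Q$ and $B_r$.
\end{defn}

\begin{theorem}\label{T3}
Let $\eta$ be equidistributed.
\begin{enumerate}
\item Every convex $u:\R^d\to\R$ with $Mu=\eta$ satisfies $u(y)=q_A(y)+O(|y|^{2-\gamma})$ as $|y|\to\infty$, for some $A\in\cA$ and $\gamma>0$.
\item For each $A\in\cA$ there is such a function $u_A$, and it is unique up to an affine function.
\item Let $R_n\to\infty$ and let $v_n$ be convex with $Mv_n=\eta$ on $B_{R_n}$. If $R_n^{-2}v_n(R_n\,\cdot)\to q_A$ locally uniformly in $B_1$, then $v_n-\ell_n\to u_A$ locally uniformly in $\R^d$ for suitable affine $\ell_n$.
\end{enumerate}
\end{theorem}

Hence the $c$-monotone plans are parametrized by $\cA\times\R^d$, exactly as for $\eta=\lambda$. Periodic measures of mean density one are equidistributed, and so is almost every realization of a Poisson process of intensity one (Example~\ref{examples}). For the Poisson process we thus obtain a complete list of $c$-monotone plans in every dimension. We also obtain almost sure convergence of the recentered optimal plans on large cubes or tori, along the full sequence.

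Our methods use that the cost is quadratic and that the first marginal is $\lambda$. For general ergodic $\eta$ we make no claim about plans without stationary increments.

Section~\ref{S2} contains a deterministic rigidity statement for the average of two potentials. Theorems~\ref{T1} and~\ref{T2} are derived from it in Sections~\ref{S3} and~\ref{S4}. In Section~\ref{S5} we show that the difference of two potentials is harmonic at large scales, however small it is compared with the fluctuations of $\eta$. Section~\ref{S6} finishes the proof of Theorem~\ref{T3}.

\section{Interpolating transports}\label{S2}

We use the following standard facts about convex functions, see \cite[Chapters 2 and 3]{Fi} or \cite{Gu}.

\begin{itemize}
\item[(M1)] If $u_n\to u$ locally uniformly, then $Mu_n\to Mu$ vaguely. The points which lie in $\partial u(y)$ for more than one $y$ form a null set.
\item[(M2)] Let $E$ be a bounded open subset of the domain, with $u,v$ continuous on $\overline E$. If $u\le v$ in $E$ and $u=v$ on $\partial E$, then $Mv(E)\le Mu(E)$. If $Mu\ge Mv$ on $E$ and $u\le v$ on $\partial E$, then $u\le v$ in $E$.
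\item[(M3)] For a finite measure $\nu$ on a bounded open convex set $\Omega$ there is a unique convex $g\in C(\overline\Omega)$ with $Mg=\nu$ and $g=0$ on $\partial\Omega$. It satisfies
$|g(y)|^d\le C_d\diam(\Omega)^{d-1}\dist(y,\partial\Omega)\,\nu(\Omega)$.
\item[(M4)] If moreover $\nu=\lambda$ and $B_{1/C}\subseteq\Omega\subseteq B_C$, then $g$ is smooth in $\Omega$. On $B_{1/(2C)}$ it satisfies $I/C'\le D^2g\le C'I$ and $|D^3g|\le C'$, with $C'=C'(C,d)$.
\end{itemize}

We also need McCann's interpolation inequality \cite{Mc97}. Consider the optimal plan between two compactly supported measures of equal mass which are bounded by $\lambda$. Its image under
\[
x_t:=(1-t)x_0+tx_1,\qquad t\in[0,1],
\]
is again bounded by $\lambda$.

\begin{lem}\label{glue}
Let $u,v$ be convex on an open convex set, and let $K$ be a compact subset on which the measures $Mu$ and $Mv$ coincide. There is a measure $\kappa$ on
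\[
\{(x_0,x_1,y): y\in K,\ x_0\in\partial u(y),\ x_1\in\partial v(y)\}
\]
such that $(x_0)_\#\kappa=\lambda|_{\partial u(K)}$, $(x_1)_\#\kappa=\lambda|_{\partial v(K)}$ and $(x_t)_\#\kappa\le\lambda$ for all $t\in[0,1]$.
\end{lem}

\begin{proof}
Put $\nu=Mu|_K$, $\mu_0=\lambda|_{\partial u(K)}$ and $\mu_1=\lambda|_{\partial v(K)}$. We may assume $\nu\ne0$. By (M1) the two subdifferentials define $c$-monotone plans $\pi_i\in\Pi(\mu_i,\nu)$. Choose finitely supported measures $\nu_n$ on $K$, of the same mass as $\nu$, which converge weakly to $\nu$. Let $\pi_i^n\in\Pi(\mu_i,\nu_n)$ be optimal, with convex potentials $u_n$ and $v_n$.

For an atom $y$ of $\nu_n$, the sets which $\pi_0^n$ and $\pi_1^n$ send to $y$ both have volume $\nu_n(\{y\})$. Couple Lebesgue measure on these two sets optimally, append the third coordinate $y$, and sum over the atoms. Call the result $\kappa_n$.

The contribution of $y$ to $(x_t)_\#\kappa_n$ is at most $\lambda$, and it is concentrated on $\partial((1-t)u_n+tv_n)(y)$. For different atoms these sets overlap only within a hyperplane. Hence $(x_t)_\#\kappa_n\le\lambda$.

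Let $\kappa$ be a weak limit point of $(\kappa_n)$. It satisfies the same bound. Its $(x_i,y)$-marginal belongs to $\Pi(\mu_i,\nu)$ and is $c$-monotone, as a limit of $c$-monotone plans. Both this marginal and $\pi_i$ are optimal by \cite[Theorem 1]{BGMS}, so they agree by Brenier's uniqueness theorem.
\end{proof}

\begin{cor}\label{mink}
If $Mu=Mv$ on an open set $E$, then $M(u+sv)\ge(1+s)^dMu$ on $E$ for all $s\ge0$.
\end{cor}

\begin{proof}
Let $K\subseteq E$ be compact and $t=s/(1+s)$. The measure $(x_t)_\#\kappa\le\lambda$ has mass $Mu(K)$ and is concentrated on $\partial((1-t)u+tv)(K)$. Now use homogeneity and inner regularity.
\end{proof}

This is a form of Minkowski's determinant inequality; compare \cite{Di} for the complex case. We need its equality case, which we reduce to the following result.

\medskip
\noindent\textbf{Theorem (Pr\'ekopa--Leindler, Dubuc \cite{Du}).} \emph{Let $f,g,h\ge0$ be measurable, with $\int f=\int g=1$ and $h(\frac{x+x'}2)\ge\sqrt{f(x)g(x')}$ for all $x,x'\in\R^d$. Then $\int h\ge1$. If equality holds, then $g=f(\cdot-b)$ almost everywhere for some $b$.}

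\medskip
This theorem also yields the uniqueness of moment measures \cite{CK}, in analogy with the classical Minkowski problem. Here it turns a local hypothesis into a global conclusion.

\begin{prop}\label{rigid}
Let $u,v:\R^d\to\R$ be convex and superlinear, and let $m=(u+v)/2$. If $Mu=Mv=Mm$, then $u-v$ is affine.
\end{prop}

\begin{proof}
The Legendre transforms are finite and superlinear. After adding constants we may assume $\int e^{-u^*}=\int e^{-v^*}=1$. For all $x_0,x_1$,
\begin{equation}\label{mid}
m^*(x_{1/2})\le\tfrac12u^*(x_0)+\tfrac12v^*(x_1),
\end{equation}
with equality if $x_0\in\partial u(y)$ and $x_1\in\partial v(y)$ for a common $y$.

Apply Lemma~\ref{glue} to $K=\overline{B_R}$. The measure $(x_{1/2})_\#\kappa$ is bounded by $\lambda|_{\partial m(K)}$. Since $Mu(K)=Mm(K)$, the two measures have the same mass and are therefore equal. By the Cauchy--Schwarz inequality,
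\[
\int_{\partial m(K)}e^{-m^*}d\lambda=\int e^{-u^*(x_0)/2}\,e^{-v^*(x_1)/2}\,d\kappa\le1 .
\]
Letting $R\to\infty$ gives $\int e^{-m^*}\le1$. In view of \eqref{mid} we are in the equality case of the Pr\'ekopa--Leindler inequality. Thus $v^*=u^*(\cdot-b)$, that is, $v(y)=u(y)+b\cdot y$.
\end{proof}

\section{Connecting monotonicity and stationarity}\label{S3}

Let $\cC$ be the set of finite convex functions on $\R^d$ modulo affine functions. We represent each class by the function which is orthogonal to the affine functions in $L^2(B_1)$. With locally uniform convergence $\cC$ is a Polish space on which the shifts act continuously. Measures carry the vague topology.

Sets of the form
\begin{equation}\label{compact}
\{[u]:\Delta u(B_j)\le C_j\text{ for all }j\ge1\}
\end{equation}
are relatively compact in $\cC$. Indeed, if $u\ge u(0)=0$, the mean of $u$ over $\partial B_r$ is convex in $r$. It is therefore at most $C_dr^{2-d}\Delta u(B_r)$, and it controls $u$ on $B_{r/2}$.

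Let $\eta$ be as in Theorem~\ref{T1}. Call a realization $\eta_0$ \emph{generic} if, as $L\to\infty$, we have $L^{-d}\eta_0(L\,\cdot)\to\lambda$ vaguely and
\[
\int\varphi(z)F(\theta_{Lz}\eta_0)\,dz\to\E F(\eta)\int\varphi
\]
for all $\varphi\in C_c(\R^d)$ and all bounded continuous $F$. By the multiparameter ergodic theorem \cite[Chapter 10]{Ka}, almost every realization is generic.

\begin{lem}\label{tight}
Let $\eta_0$ be generic, $\Omega$ bounded, open and convex, and $L_n\to\infty$. Let $u_n:\R^d\to\R$ be convex with $Mu_n=\eta_0$ on $L_n\Omega$, and assume that $V_n:=L_n^{-2}u_n(L_n\,\cdot)\to V$ locally uniformly in $\Omega$. Let $Z$ be uniformly distributed on $\Omega$. Then the laws of
\begin{equation}\label{triple}
\big(Z,\ \theta_{L_nZ}\eta_0,\ \theta_{L_nZ}[u_n]\big)
\end{equation}
are tight. Let $(Z,\eta',[u])$ have a limiting law. For almost every $z$, conditionally on $Z=z$, the pair $(\eta',[u])$ is stationary, $\eta'$ has the law of $\eta$, $Mu=\eta'$, and $u$ has type $D^2V(z)$.
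\end{lem}

Here $D^2V(z)$ is the Aleksandrov Hessian, that is, the density of the absolutely continuous part of the measure $D^2V$. By (M1) we have $MV=\lambda$, so $D^2V(z)\in\cA$ for almost every $z$.

\begin{proof}
Take nonnegative $\varphi\in C_c(\Omega)$ and $\psi\in C_c^\infty(\R^d)$ with $\int\psi=1$. Since $D^2V_n\to D^2V$ vaguely, a change of variables gives
\begin{equation}\label{hess}
\int\varphi(z)\int\psi(y-L_nz)\,D^2u_n(dy)\,dz\ \longrightarrow\ \int\varphi(z)\,D^2V(dz).
\end{equation}
Tightness follows from Markov's inequality, \eqref{compact} and genericity.

Consider a limiting law. We have $Mu=\eta'$ by (M1). By genericity $\eta'$ is independent of $Z$ and distributed as $\eta$. A fixed shift $\theta_h$ of the last two entries of \eqref{triple} amounts to changing $Z$ by $h/L_n\to0$. Hence almost all conditional laws given $Z$ are stationary. By \eqref{hess} and lower semicontinuity, the intensity of the matrix-valued random measure $D^2u$ under the conditional law is at most $A:=D^2V(z)$, for almost every $z$.

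Fix such a $z$ and put $u_R=R^{-2}u(R\,\cdot)$. By the ergodic theorem, $D^2u_R\to G\lambda$ vaguely almost surely, where $G$ is a random positive semidefinite matrix with $\E G\le A$. By \eqref{compact} we get $[u_R]\to[q_G]$. As $u_R(0)\to0$ and $\partial u_R(0)\to\{0\}$, in fact $u_R\to q_G$ locally uniformly. Since $Mu_R\to\lambda$, (M1) yields $\det G=1$.

By the arithmetic--geometric mean inequality, $\tr(A^{-1}G)\ge d$, with equality only if $G=A$. But $\E\tr(A^{-1}G)\le d$. Hence $G=A$ almost surely.
\end{proof}

We can now prove \textbf{Theorem~\ref{T1}}: \emph{for each $A\in\cA$ there is a $c$-monotone plan of type $A$ with stationary increments, and $\eta$ determines it up to translation.}

\begin{proof}
a. Fix a generic $\eta_0$. Transport Lebesgue measure on the ellipsoid $t_nAB_n$ optimally to $\eta_0|_{B_n}$, where $t_n\to1$ makes the masses equal. Extend the Brenier potential by $+\infty$ outside the closed ellipsoid, and let $u_n$ be its Legendre transform, normalized by $u_n(0)=0$. Then $Mu_n=\eta_0|_{B_n}$.

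The functions $n^{-2}u_n(n\,\cdot)$ are uniformly Lipschitz. The subdifferential of any limit point carries a plan between $\lambda|_{AB_1}$ and $\lambda|_{B_1}$. The $c$-monotone plan between these measures is unique, so the limit equals $q_A$ on $B_1$. Now apply Lemma~\ref{tight}.

b. Let $(\eta,[u])$ and $(\eta,[v])$ be stationary, with $Mu=Mv=\eta$ and with $u,v$ of type $A$. Realize $[u]$ and $[v]$ conditionally independently given $\eta$. Then the triple $(\eta,[u],[v])$ is stationary. By Corollary~\ref{mink},
\[
\sigma:=M\Big(\frac{u+v}2\Big)-\eta
\]
is a nonnegative stationary random measure. Both $u$ and $(u+v)/2$ have type $A$, so (M1) gives $\sigma(B_R)=o(R^d)$ almost surely. Averaging over shifts and using bounded convergence, we obtain
\[
\E\min(1,\sigma(B_1))\le\E\min\big(1,R^{-d}\sigma(B_{R+1})\big)\to0 .
\]
Thus $\sigma=0$, and Proposition~\ref{rigid} shows that $[u]=[v]$ almost surely.

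Two conditionally independent random elements can be almost surely equal only if their conditional laws are the same point mass. This point mass defines $U_A(\eta)$.
\end{proof}

By part b, all limiting laws in Lemma~\ref{tight} agree.

\begin{cor}\label{limit}
In the situation of Lemma~\ref{tight}, the triples \eqref{triple} converge in law. In the limit, given $Z=z$, the last two entries are distributed as $(\eta,U_{D^2V(z)}(\eta))$.
\end{cor}

\section{From uniqueness to optimality}\label{S4}

The next lemma is essentially known \cite{HS,Hu}. We recall the argument, in the form used for matchings in \cite{Ho}, because our plans may use additional randomness.

\begin{lem}\label{exists}
If $\inf I_c<\infty$, an optimal stationary plan exists. Every optimal plan is almost surely $c$-monotone and has drift zero.
\end{lem}

\begin{proof}
The laws of a minimizing sequence $(\eta,\pi_n)$ are tight. A limit $(\eta,\pi)$ is stationary, its cost is at most $\inf I_c$, and the marginals of $\pi$ are bounded by $\lambda$ and $\eta$. The uniform second moment bound shows that the first marginal has intensity one. By stationarity the second marginal has the same intensity. Hence the marginals are $\lambda$ and $\eta$.

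Let $\pi$ be optimal, and suppose that it fails to be $c$-monotone with positive probability. By \cite[Theorem 1]{BGMS} there is a cube $Q$ such that, with positive probability, $\pi|_{Q\times Q}$ is not optimal for its own marginals. Tile $\R^d$ by a uniformly shifted grid of copies $Q'$ of $Q$, and replace each $\pi|_{Q'\times Q'}$ by the unique optimal plan with the same marginals. The result is stationary and cheaper, a contradiction.

The drift exists by the ergodic theorem, and it is shift invariant. The translate of $\pi$ by $-b(\pi)$ is therefore stationary, and its cost is $I_c[\pi]-\E|b(\pi)|^2$. Thus $b(\pi)=0$.
\end{proof}

\begin{lem}\label{typeI}
A stationary $c$-monotone plan has stationary increments and has type $I$.
\end{lem}

\begin{proof}
Shifting both coordinates by $h$ replaces the potential $u(y)$ by $u(y+h)-h\cdot y$. This gives the first claim.

Put $T=\nabla u^*$. The field $T(x)-x$ is stationary and finite. By the ergodic theorem the set $\{|T(x)-x|>N\}$ has an asymptotic density, and this density tends to zero almost surely as $N\to\infty$. So $T(R\,\cdot)/R\to\mathrm{id}$ locally in measure. For monotone maps this implies locally uniform convergence. Hence $u^*$ has type $I$, and so has $u$.
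\end{proof}

We turn to \textbf{Theorem~\ref{T2}}: \emph{stationary $c$-monotone plans are translates of the optimal plan, and they are optimal precisely when their drift vanishes.}

\begin{proof}
Let $\pi_0$ be optimal and let $\pi$ be stationary and $c$-monotone. Realize them conditionally independently given $\eta$, and denote their maps by $T_0$ and $T$. By Lemmas~\ref{exists} and~\ref{typeI} and Theorem~\ref{T1}, there is a random vector $b$ with $T=T_0(\cdot-b)$. Writing $D_0(x)=x-T_0(x)$, we have
\[
x-T(x)=b+D_0(x-b).
\]
The spatial average of $D_0$ is zero. The spatial average $e_0$ of $|D_0|^2$ satisfies $\E e_0=I_c[\pi_0]$. Hence $b(\pi)=b$, and the spatial average of $|x-T(x)|^2$ is $e_0+|b|^2$.

The ergodic theorem for nonnegative fields now gives $I_c[\pi]=I_c[\pi_0]+\E|b|^2$. Together with Lemma~\ref{exists} this proves the equivalence. If $\pi$ is optimal too, then $b=0$ and $\pi=\pi_0$.
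\end{proof}

\section{Comparing two potentials}\label{S5}

From here on $\eta$ is deterministic. We write $q=q_I$. The aim of this section is the following uniqueness statement, which holds for any Monge--Amp\`ere measure.

\begin{prop}\label{liouville}
Let $u,v$ be convex functions of the same type, with $Mu=Mv$. If $v-u=O(|y|^{2-\gamma})$ at infinity for some $\gamma>0$, then $v-u$ is affine.
\end{prop}

We use a compactness argument in the spirit of Avellaneda and Lin \cite{AL}. Harmonic approximation of a single transport map is the basis of \cite{GHO}, where the error depends on the distance of the data from $\lambda$. We need an error which is small relative to the difference of two potentials. Accordingly, the numbers $m_n$ in the next lemma may be arbitrarily small.

\begin{lem}\label{linear}
Let $u_n,v_n:\R^d\to\R$ be convex and superlinear, with $Mu_n=Mv_n=:\eta_n$, and assume $u_n,v_n\to q$ locally uniformly. Let $m_n>0$, and suppose that the functions $f_n=(v_n-u_n)/m_n$ are locally uniformly bounded. Then a subsequence of $(f_n)$ converges locally uniformly to a harmonic function.
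\end{lem}

\begin{proof}
The subdifferentials of $u_n$, $v_n$, $u_n^*$ and $v_n^*$ converge locally uniformly to the identity. Put $F_n=(u_n^*-v_n^*)/m_n$. The definition of the Legendre transform gives
\begin{equation}\label{sandwich}
f_n\circ\nabla v_n^*\le F_n\le f_n\circ\nabla u_n^*\qquad\text{a.e.}
\end{equation}
In particular the $F_n$ are locally uniformly bounded.

\emph{Step 1: $(\nabla F_n)$ is bounded in $L^1(B_\rho)$ for every $\rho$.}
Fix a large $n$. Let $u$ and $v$ be obtained from $u_n$ and $v_n$ by mollifying at a small scale $\eps$ and adding $\eps q$. Put
\[
w=v-u,\qquad u_t=u+tw,\qquad a_t=\cof D^2u_t,\qquad a=\int_0^1a_t\,dt .
\]
The maps $\nabla u_t$ are diffeomorphisms of $\R^d$ which are close to the identity on $B_{\rho+2}$. In particular $\nabla u_t^*(B_\rho)\subseteq B_{\rho+1}$. With constants depending only on $\rho$ and $d$,
\begin{equation}\label{trace}
\int_{B_{\rho+2}}\tr a_t\le\int_{B_{\rho+2}}\det(I+D^2u_t)=\lambda\big((\mathrm{id}+\nabla u_t)(B_{\rho+2})\big)\le C .
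\end{equation}

Cofactor matrices of Hessians are divergence free, so
\[
\operatorname{div}(a\nabla w)=\det D^2v-\det D^2u .
\]
Test this with $\zeta^2w$, where $\zeta\in C_c^\infty(B_{\rho+2})$ equals one on $B_{\rho+1}$. As $\eps\to0$ the contribution of the right side tends to zero, by (M1) and $Mu_n=Mv_n$. The Cauchy--Schwarz inequality and \eqref{trace} then give
\begin{equation}\label{cacc}
\int\zeta^2\,a\nabla w\cdot\nabla w\le4\int w^2\,a\nabla\zeta\cdot\nabla\zeta+o(1)\le C\sup_{B_{\rho+2}}|w|^2+o(1).
\end{equation}

Since $\frac d{dt}u_t^*=-w\circ\nabla u_t^*$, we have $\nabla u^*-\nabla v^*=\int_0^1\big((D^2u_t)^{-1}\nabla w\big)\circ\nabla u_t^*\,dt$. Substituting $x=\nabla u_t(y)$, we obtain
\[
\int_{B_\rho}|\nabla u^*-\nabla v^*|\le\int_0^1\!\!\int_{B_{\rho+1}}|a_t\nabla w|\,dy\,dt
\le\Big(\int_{B_{\rho+1}}\tr a\Big)^{1/2}\Big(\int_{B_{\rho+1}}a\nabla w\cdot\nabla w\Big)^{1/2}.
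\]
Insert \eqref{trace} and \eqref{cacc}, let $\eps\to0$, and divide by $m_n$. By Fatou's lemma,
\[
\int_{B_\rho}|\nabla F_n|\le C\sup_{B_{\rho+3}}|f_n| .
\]
Along a subsequence we may thus assume $F_n\to F$ in $L^1_{\rm loc}$.

\emph{Step 2: $F$ is harmonic.}
Let $\zeta\in C_c^\infty(\R^d)$. Both $\zeta\circ\nabla u_n^*$ and $\zeta\circ\nabla v_n^*$ have integral $\int\zeta\,d\eta_n$. For large $n$ they vanish outside a fixed ball $B$ containing the support of $\zeta$. Subtracting, we get
\[
\int_B X_n\cdot\nabla F_n=0,\qquad X_n=\int_0^1\nabla\zeta\big(s\nabla u_n^*+(1-s)\nabla v_n^*\big)\,ds .
\]
Now $X_n\to\nabla\zeta$ in $L^\infty(B)$. By Step 1, $\int\nabla\zeta\cdot\nabla F_n\to0$, so $\int F\Delta\zeta=0$.

\emph{Step 3: $f_n\to F$ locally uniformly.}
By symmetry between $u_n$ and $v_n$, it suffices to show $\limsup f_n(y_n)\le F(y_0)$ whenever $y_n\to y_0$. Fix $\tau>F(y_0)$. Choose $r$ such that $F<\tau$ on the closed ball of radius $2r$ about $y_0$, and let $B$ be the concentric open ball of radius $r$. By \eqref{sandwich} and $\eta_n=(\nabla v_n^*)_\#\lambda$,
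\begin{equation}\label{small}
\eta_n(B\cap\{f_n>\tau\})\le\lambda\{x:|x-y_0|<2r,\ F_n(x)>\tau\}\to0 .
\end{equation}

As in \cite{CG}, we use the solution itself as a barrier. Let $\ell_n$ be an affine function supporting $u_n$ at $y_n$, and put
\[
\bar u=u_n-\ell_n,\qquad \bar v=v_n-\ell_n-\tau m_n .
\]
Then $\bar u\ge0=\bar u(y_n)$, and $\bar u\ge r^2/10$ on $\partial B$ for large $n$. Choose $K>0$ with $f_n-\tau\le K$ on $\overline B$ for all $n$, and set
\[
s=10Km_n/r^2,\qquad E=\{y\in B:(1+s)\bar u(y)<\bar v(y)\}.
\]
The set $E$ is open and contained in $\{f_n>\tau\}$, and $\bar v\le(1+s)\bar u$ on $\partial E$.

Let $g\le0$ solve $Mg=\eta_n|_E$ in $B$ with zero boundary values. By Corollary~\ref{mink},
\[
M(\bar v+sg)\ge(1+s)^d\eta_n=M\big((1+s)\bar u\big)\qquad\text{on }E .
\]
So (M2) gives $\bar v+sg\le(1+s)\bar u$ in $E$. The same inequality is trivial in $B\setminus E$. Evaluating at $y_n$ and using (M3), we find
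\[
f_n(y_n)-\tau\le\frac{s}{m_n}|g(y_n)|\le\frac{CK}{r}\,\eta_n(E)^{1/d}.
\]
The right side tends to zero by \eqref{small}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{liouville}]
After a linear change of variables of determinant one, the type is $I$. We may assume $\gamma\le1$. Put $\beta=2-\gamma/2$, $w=v-u$ and
\[
\omega(R)=\min_{\ell\text{ affine}}\ \sup_{B_R}|w-\ell| .
\]
Suppose that $w$ is not affine. Then $R^{-\beta}\omega(R)$ is continuous, positive for large $R$, and tends to zero. Let $R_n$ maximize it over $[n,\infty)$. Then $\omega(sR_n)\le s^\beta\omega(R_n)$ for all $s\ge1$. Let $\ell_n$ attain $\omega(R_n)$ and put
\[
f_n(y)=\frac{(w-\ell_n)(R_ny)}{\omega(R_n)} .
\]
The best affine approximations of $f_n$ on $B_{2^j}$ and on $B_{2^{j+1}}$ differ by at most $C2^{j\beta}$ on $B_{2^j}$. Summing over $j$ and using $\beta>1$, we get $|f_n|\le Cs^\beta$ on $B_s$ for $s\ge1$.

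Apply Lemma~\ref{linear} to $R_n^{-2}u(R_n\,\cdot)$ and $R_n^{-2}(v-\ell_n)(R_n\,\cdot)$. A subsequence of $(f_n)$ converges locally uniformly to a harmonic function of growth order at most $\beta<2$. This function is affine. But each $f_n$ has uniform distance one from the affine functions on $B_1$, a contradiction.
\end{proof}

\section{Completing the classification}\label{S6}

It remains to find the type of a solution and to construct a solution of each type. We follow Caffarelli's method of approximating a solution on its sublevel sets \cite{Caf}; compare also \cite{CL03,JW}. Since $\eta$ is close to $\lambda$ only in a weak sense, we start with a suitable stability estimate.

\begin{lem}\label{stab}
Let $\Omega$ be open and convex, and suppose that it lies between concentric balls of radii $1$ and $d$. Let $\nu$ be a measure with $|\nu(Q)-\lambda(Q)|\le\eps\le1$ for all half-open cubes $Q$ of side at most one which meet $\Omega$. Let $u,g\in C(\overline\Omega)$ be convex and vanish on $\partial\Omega$, with $Mu=\nu$ and $Mg=\lambda$ in $\Omega$. Then $|u-g|\le C\eps^\chi$, where $C$ and $\chi>0$ depend only on $d$.
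\end{lem}

\begin{proof}
By (M3), $|u|$ and $|g|$ are at most $C\dist(\cdot,\partial\Omega)^{1/d}\le C_0$. Let $m=\max|u-g|>0$ and $s=m/(4C_0)$. Put
\[
f=\big((1+s)g-u-m/4\big)_+\quad\text{if }m=\max(g-u),\qquad
f=\big(u-(1-s)g-m/4\big)_+\quad\text{otherwise}.
\]
In both cases $\max f\ge m/2$. Also $f$ vanishes within distance $m^d/C$ of $\partial\Omega$. By convexity of $u$ and $g$, its extension by zero is Lipschitz with constant $\Lambda=Cm^{-d}$.

Apply (M2) to the sets $\{f>t\}$ and integrate over $t$. In the first case this gives $\int f\,d\nu\ge(1+s)^d\int f\,d\lambda$. In the second it gives $\int f\,d\nu\le(1-s)^d\int f\,d\lambda$. Either way,
\[
\Big|\int f\,d(\nu-\lambda)\Big|\ge s\int f\,d\lambda\ge\frac{m^2}C\Big(\frac m\Lambda\Big)^d .
\]
A partition into cubes of side $\rho=\eps^{1/(d+1)}$ bounds the left side by $C(\Lambda\rho+\rho^{-d}\eps)\le C\Lambda\rho$. The claim follows.
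\end{proof}

For the rest of the proof let $\eta$ be equidistributed.

\begin{lem}\label{step}
There are $r_0,C,\alpha>0$, depending only on $d$ and the constants in Definition~\ref{equi}, with the following property. Let $u$ be convex on an open convex set $D$, with $Mu=\eta$ and $u\ge u(0)=0$, and put $S_h=\{u<h\}$. Assume that $S_{4h}$ is relatively compact in $D$ and that $B_r\subseteq S_h$ for some $r\ge r_0$. Let $g_h$ solve $Mg_h=\lambda$ in $S_h$ with boundary value $h$, and put $H_h=D^2g_h(0)\in\cA$. Then
\begin{gather}
\{q_{H_h}<h/C\}\subseteq S_h,\label{incl}\\
|u-q_{H_h}|\le Cr^{-\alpha}h+Ch^{-1/2}q_{H_h}^{3/2}\quad\text{on }\{q_{H_h}<h/C\},\label{taylor}\\
e^{-Cr^{-\alpha}}H_h\le H_{4h}\le e^{Cr^{-\alpha}}H_h .\label{next}
\end{gather}
\end{lem}

\begin{proof}
By John's lemma there is a linear map $L$ such that $LS_h$ lies between concentric balls of radii $1$ and $d$. Put $a=|\det L|^{2/d}$. The function $a(u-h)\circ L^{-1}$ has Monge--Amp\`ere measure $|\det L|\,L_\#\eta$. Apply Definition~\ref{equi}, taking for $K$ the preimage of the concentric ball of radius $2d$. It shows that Lemma~\ref{stab} applies with $\eps=Cr^{-\delta}$. Thus $a|u-g_h|\le Cr^{-\delta\chi}$ on $S_h$.

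By comparison with the two balls, the minimum of $a(g_h-h)$ lies in $[-d^2/2,-1/2]$. The minimum of $a(u-h)$ is $-ah$. So $ah$ is bounded above and below if $r_0$ is large. By (M3) the origin then has distance at least $1/C$ from $\partial(LS_h)$.

Multiply $L$ by a bounded factor to achieve $ah=1$. By convexity $S_{4h}\subseteq4S_h$, so
\[
B_{1/C}\subseteq LS_h\subseteq LS_{4h}\subseteq B_C .
\]
Let $U$, $G$ and $\tilde G$ be the functions $u/h$, $g_h/h$ and $g_{4h}/h$ in the variable $z=Ly$. Then $MG=M\tilde G=\lambda$. The estimate above, applied to $h$ and to $4h$, shows that both functions are within $\vartheta=Cr^{-\delta\chi}$ of $U$. By (M4) they are uniformly convex and bounded in $C^3$ on a fixed ball about the origin.

Interpolation gives $|D^2G(0)-D^2\tilde G(0)|\le C\vartheta^{1/3}$. This is \eqref{next} with $\alpha=\delta\chi/3$. From $|G(0)|\le\vartheta$ and $G\ge-\vartheta$ we get $|\nabla G(0)|\le C\vartheta^{1/2}$. Hence, on the same ball,
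\[
\big|U(z)-\tfrac12z\cdot D^2G(0)z\big|\le C\vartheta^{1/2}+C|z|^3 .
\]
Finally, $q_{H_h}(y)=\frac h2\,z\cdot D^2G(0)z$ is comparable to $h|z|^2$. This yields \eqref{incl} and \eqref{taylor}.
\end{proof}

We may assume $\alpha\le1$. Now we prove \textbf{Theorem~\ref{T3}}: \emph{every entire solution of $Mu=\eta$ has a type, each type occurs exactly once modulo affine functions, and solutions on large balls converge accordingly.}

\begin{proof}
a. The range of $\partial u$ has positive volume, so the convex set $\{u^*<\infty\}$ has an interior point $p$. The function $u(y)-p\cdot y$ is coercive. Equidistribution is preserved by translations of $\R^d$, with a different constant. We may therefore assume that $u\ge u(0)=0$ and that all $S_h$ are bounded.

Put $A_k=H_{4^k}$, and let $r_k$ be the largest radius with $B_{r_k}\subseteq S_{4^k}$. Since $r_k\to\infty$, \eqref{next} gives $\|A_k\|=e^{o(k)}$. Then \eqref{incl} gives $r_k\ge2^{k/2}$ for large $k$. Using \eqref{next} again, we find $A\in\cA$ with $A_k=A+O(2^{-\alpha k/2})$.

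For large $|y|$ choose $k$ such that $2^k$ is comparable to $|y|^{1+\alpha/8}$. By \eqref{taylor},
\[
|u(y)-q_A(y)|\le C2^{(2-\alpha/2)k}+C2^{-k}|y|^3\le C|y|^{2-\alpha/8}.
\]

b and c. Uniqueness follows from part a and Proposition~\ref{liouville}. Sequences as in part c exist: solve $Mv_n=\eta$ on $\{q_A<n^2\}$ with boundary value $n^2$, apply Lemma~\ref{stab}, and restrict to the inscribed ball. It thus suffices to show that every sequence as in part c has a subsequence which, after subtraction of affine functions, converges to an entire solution of type $A$.

Subtract from $v_n$ a supporting affine function at the origin. This preserves the convergence of the rescaled functions. Let $A_k^n$ be the matrix $H_{4^k}$ of $v_n$. Choose $k_n$ such that $2^{k_n}/R_n$ stays between two small positive constants. Then, for large $n$, Lemma~\ref{step} applies at height $4^{k_n}$ with $r$ comparable to $R_n$.

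By \eqref{incl} the matrices $A^n_{k_n}\in\cA$ are bounded below, hence also above. For any limit point $H$, \eqref{taylor} gives $|q_A-q_H|\le C|y|^3$ near the origin. Thus $A^n_{k_n}\to A$.

Now descend in $k$. If $A/2\le A^n_{k+1}\le2A$, then \eqref{incl} and convexity give
\[
S_{4^k}\supseteq\tfrac14S_{4^{k+1}}\supseteq B_{2^k/C} .
\]
So Lemma~\ref{step} applies at height $4^k$, with error $C2^{-\alpha k}$ in \eqref{next}, provided $k\ge k_0$. Choose $k_0$, independent of $n$, so large that the sum of these errors is less than $\log(3/2)$. For large $n$ the induction then continues down to $k_0$, and
\[
|A^n_k-A|\le C2^{-\alpha k}+|A^n_{k_n}-A|,\qquad k_0\le k\le k_n .
\]
In particular $0\le v_n\le4^k$ on $B_{2^k/C}$. Hence a subsequence converges locally uniformly to a convex $u:\R^d\to\R$, and $Mu=\eta$ by (M1). Passing to the limit in \eqref{taylor} gives
\[
|u(y)-q_A(y)|\le C2^{(2-\alpha)k}+C2^{-k}|y|^3\qquad\text{for }|y|\le2^k/C,\ k\ge k_0 .
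\]
Choosing $k$ as in part a shows that $u$ has type $A$.
\end{proof}

We close with the two classes of measures mentioned in the introduction.

\begin{exmp}[Periodic measures and Poisson samples]\label{examples}
Let $\eta$ be periodic with mean density one, and let $Q,K,r$ be as in Definition~\ref{equi}. Only the period cells which meet $\partial Q$ contribute to $\eta(Q)-\lambda(Q)$. Let $\rho$ exceed their diameter. By Steiner's formula and the monotonicity of intrinsic volumes, their total volume is at most
\[
2\lambda\big((K+B_\rho)\setminus K\big)\le2\big((1+\rho/r)^d-1\big)\lambda(K).
\]
So $\eta$ is equidistributed with $\delta=1$. For a period $e$, Theorem~\ref{T3} shows that $u_A(\cdot+e)-u_A$ is affine, and the type forces its gradient to be $Ae$. Hence $u_A$ is a quadratic polynomial plus a periodic function. This recovers the Liouville theorems of \cite{CL04,LL,JLTT}.

Now let $\eta$ be a Poisson process of intensity one, and let $R\ge2$ be an integer. Given a parallelepiped $Q\subseteq B_R$, round its vertices to a grid of mesh $R^{-d}$. Take the inner and outer parallel bodies of their convex hull at distance $CR^{-d}$. This brackets $Q$ between two sets whose volumes differ by at most $C$, taken from a family of at most $R^C$ sets. By Bernstein's inequality and the Borel--Cantelli lemma there is almost surely a finite $C'$ such that
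\[
|\eta(Q)-\lambda(Q)|\le C'\big(\sqrt{\lambda(Q)\log R}+\log R\big)\qquad\text{for all }R\ge2\text{ and }Q\subseteq B_R .
\]
A convex set $K\supseteq B_1$ lies in $B_R$ for some $R\le C\lambda(K)$. If $K$ contains $Q$ and $B_r$, the right side is therefore at most $C''\lambda(K)^{2/3}\le C'''r^{-d/3}\lambda(K)$. Thus $\eta$ is almost surely equidistributed, and Theorem~\ref{T3} applies. For each $A\in\cA$, the class $[u_A]$ almost surely equals the class $U_A(\eta)$ of Theorem~\ref{T1}.
\end{exmp}

\end{document}
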